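# Ginibre statistics for the directed Erdős–Rényi graph of constant average degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $N\times N$ matrix with independent Bernoulli$(d/N)$ entries, where $d>1$ is fixed. The limiting spectral measure of $A$ depends on $d$ and is not the circular law. We prove that the local eigenvalue statistics are nevertheless universal. On the annulus $1<|z|<\sqrt d$ the limiting measure has a strictly positive density $\rho_d$. For all $z$ in the annulus outside a set of area $o(1)$, the eigenvalues at distance of order $N^{-1/2}$ from $z$ form asymptotically a Ginibre point process of intensity $\rho_d(z)$. The proof rests on a local law at the scale of the eigenvalue spacing, and it takes all the randomness it needs from rare subtrees of the graph.

## 1. Introduction

**Local statistics of non-Hermitian random matrices.** The eigenvalue density of a large non-Hermitian random matrix depends on the model. Its statistics on the scale of the eigenvalue spacing are expected to be those found by Ginibre [13] for Gaussian entries. The first step towards such a statement is usually a local law. Bourgade, Yau and Yin [8] proved the local circular law. It was extended to models with a non-constant density by Xi, Yang and Yin [28], who treated products $TX$ with a deterministic factor, and by Alt, Erdős and Krüger [3]. Universality itself was proved by Tao and Vu [25] under four matching moments. The matching was removed at the edge in [9] and in the bulk in [19, 11, 21].

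These results use the smallness of the higher moments of the entries. Such methods still work for sparse matrices with $N^c$ nonzero entries per row [14, 22], and eigenvector delocalization is known down to about $\log N$ entries per row [4]. They give nothing when this number stays bounded. The basic example is the adjacency matrix $A$ of the directed Erdős–Rényi graph with average degree $d$. The circular law holds when $d\to\infty$ [23]. For fixed $d$, Sah, Sahasrabudhe and Sawhney [24] proved that the spectral measure converges to a non-universal limit, and Coste and Zhu [10] located the spectral edge at $\sqrt d$. The global law for regular digraphs is due to He and Huang [15]. For undirected regular graphs of fixed degree, GOE statistics were obtained recently in [20, 16]. Regular graphs look the same from almost every vertex. For $A$, the diagonal of the resolvent stays random, and no formula for the density is known.

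In this paper we prove Ginibre universality for $A$ in the annulus $1<|z|<\sqrt d$, for every $d>1$. We know of no earlier published local universality theorem for a non-Hermitian matrix with independent entries and bounded average degree.

**Basic ideas.** A directed path with $\ell$ interior vertices acts in the eigenvalue equation as an edge of weight $z^{-\ell}$. For $|z|>1$ the graph therefore contains a supply of weaker and weaker random edges. The proof has three steps.

(A) We remove the long paths and put them back in order of length. Meanwhile we lower the imaginary part $\eta$ of the spectral parameter in Girko's Hermitization from a constant to $O(1/N)$. The resolvent entries are controlled throughout by a maximum principle.

(B) We regard $z\mapsto \operatorname{graph}((A-z)/\eta)$ as a holomorphic curve in a Grassmannian. Its squared speed is a smoothed eigenvalue density. Along the flow in (A), the part of the squared speed that is spread over many directions can essentially only increase. The total is fixed after integration over $z$. Hence, at most points, the speed is deterministic and entirely spread out.

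(C) Adding finitely many tree components changes the law of the graph by $o(1)$ in total variation. A vertex with many long arms acts as a Gaussian perturbation of rank one. With such vertices we imitate a Cauchy random matrix, and Cauchy perturbations of curves as in (B) have Ginibre statistics.

Several ingredients have precedents. Step (A) is a discrete form of the method of characteristics [27]; a flow that adds edges one at a time also appears in [17]. Small entries serve as a hidden Gaussian component in the work of Aggarwal, Lopatto and Yau on Lévy matrices [1]. The expansion of a determinant in orthogonal minors follows Bordenave, Chafaï and García-Zelada [5]. The appendix uses the monomer–dimer recursion as in [7], and the concavity of the Bethe entropy due to Vontobel [26].

**Conventions.** We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the Schatten norm and $\langle\cdot\rangle$ for the average over an index. The notation $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. The constants $c,C$ may depend on $d$ and on a fixed annulus $\Omega$. An event holds *with high probability* if its probability tends to one. Area measure is $dz$, and $\mathbf J$ is the all-ones matrix. Cycles and components are taken without regard to orientation.

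## 2. The main results

### 2.1. Definition of the model

Fix $d>1$. Let $A$ be an $N\times N$ matrix with independent Bernoulli$(d/N)$ entries, and let $\lambda_1,\dots,\lambda_N$ be its eigenvalues. We draw an edge $u\to v$ when $A_{uv}=1$. The singular value distribution of $A-z$ converges in probability to a law $\nu_z$ that depends only on $|z|$ (Appendix A.1). Put
$$U(z)=\int\log x\,d\nu_z(x),\qquad \mathcal A=\{1<|z|<\sqrt d\},\qquad \Xi_{N,z}=\sum_j\delta_{\sqrt N(\lambda_j-z)}.$$
The limiting spectral measure of [24] is $(2\pi)^{-1}\Delta U$. Our proofs do not use this fact.

The Ginibre process $\mathrm{Gin}_\rho$ of intensity $\rho$ is the determinantal process on $\mathbb C$ with kernel $\rho\exp\big(\pi\rho(\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)\big)$.

### 2.2. The main theorem

**Theorem 2.1 (Ginibre universality).** *Let $d>1$.*

*(i) On $\mathcal A$, the measure $(2\pi)^{-1}\Delta U$ has a density $\rho_d$, which is bounded below by a positive constant on compact subsets.*

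*(ii) For every continuous, compactly supported $f:\mathbb C\to[0,\infty)$,*
$$\lim_{N\to\infty}\int_{\mathcal A}\Big|\mathbb E e^{-\Xi_{N,z}(f)}-\mathbb Ee^{-\mathrm{Gin}_{\rho_d(z)}(f)}\Big|\,dz=0 .$$

*Remark 1:* Fix a metric for weak convergence of laws of point processes. Then (ii) says that the law of $\Xi_{N,z}$ is within $o(1)$ of that of $\mathrm{Gin}_{\rho_d(z)}$ for all $z\in\mathcal A$ outside a deterministic set of area $o(1)$. We do not prove convergence at a prescribed point $z$, because step (B) integrates over $z$.

*Remark 2:* The unit disc is not covered, since long paths are not weak there. By the sparse circular law [23], the fraction of eigenvalues outside $\mathcal A$ tends to zero as $d\to\infty$.

### 2.3. Hermitization and the local law

Fix a closed annulus $\Omega\subset\mathcal A$. We enlarge it slightly when needed. Choose $\varepsilon>0$ with $4d\varepsilon<1$ and $d(1-\varepsilon)>\max_\Omega|z|^2$. Split the vertices into a set $V_2$ of size $\lfloor\varepsilon N\rfloor$ and its complement $V_1$, of size $n$. In the corresponding block form, define
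$$Y(z)=A_{11}-z+A_{12}(z-A_{22})^{-1}A_{21}.$$
The graph on $V_2$ is subcritical. With high probability each of its components has at most one cycle, so $A_{22}$ has spectral radius at most one. The eigenvalues of $A$ in $\mathcal A$ are then the zeros of $\det Y$, with multiplicities.

For a square matrix $Y$ and an *absorption* $\eta>0$, put $H=(Y^*Y+\eta^2)^{-1}$, $\tilde H=(YY^*+\eta^2)^{-1}$ and
$$G=\begin{pmatrix}-i\eta&Y\\Y^*&-i\eta\end{pmatrix}^{-1}=\begin{pmatrix}i\eta\tilde H&YH\\HY^*&i\eta H\end{pmatrix},\qquad g_j=\operatorname{Im}G_{jj},\qquad g=\langle g_j\rangle,\qquad \varphi=-\log\det H .$$
The two halves of the index set are the *row* and *column* indices. The $g_j$ have the same average over each half. We have $\partial_\eta\varphi=2ng$ and the Ward identity $\sum_{j'}|G_{jj'}|^2=g_j/\eta$.

Let $L=\{(\eta x,Yx):x\in\mathbb C^n\}$. The orthogonal projection onto $L$ is
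$$P=\begin{pmatrix}\eta^2H&\eta HY^*\\ \eta YH&1-\eta^2\tilde H\end{pmatrix}.\tag{2.1}$$
When $Y$ is holomorphic in $z$, the velocity of $L$ in the variable $\sqrt N z$ is the map $K=N^{-1/2}(1-P)\partial_zP$ from $L$ to $L^\perp$. It has the same nonzero singular values as $N^{-1/2}\eta\tilde H^{1/2}Y'H^{1/2}$. Define
$$X=\|K\|_2^2=N^{-1}\partial_z\partial_{\bar z}\varphi,\qquad \Theta=\log\det(1+K^*K)\le X .$$
Multiplying $\eta$ by $1+s$, with $s$ small, multiplies $g_j$ and the singular values of $K$ by factors $1+O(s)$.

**Theorem 2.2 (Local law).** *Part (i) of Theorem 2.1 holds. Moreover, there is $C_0$ such that, for $Y(z)$ with $\eta=m/n$,*
$$\lim_{m\to\infty}\limsup_{N\to\infty}\ \mathbb E\min\Big\{1,\int_\Omega\big(|X-\pi\rho_d|+\|K\|^2\big)dz\Big\}=0,\tag{2.2}$$
$$\lim_{m\to\infty}\limsup_{N\to\infty}\ \sup_{z\in\Omega}\mathbb P(g>C_0)=0.\tag{2.3}$$

Fix $R,\rho>0$ and a point $z_0$. Write $Y(\zeta)$, $L(\zeta)$, and so on, for the values at $z=z_0+\zeta/\sqrt N$, with $\eta=m/n$.

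**Definition 2.3.** We call $Y$ *$\delta$-flat* at $z_0$ if $g(0)\le C_0$ and, for $|\zeta|\le R$, the plane $L(\zeta)$ is the graph of a holomorphic map $\Gamma(\zeta):L(0)\to L(0)^\perp$ with
$$\|\Gamma(\zeta)\|\le\delta,\qquad\|\Gamma(\zeta)-\zeta\Gamma'(0)\|_2\le\delta,\qquad\big|\|\Gamma'(0)\|_2^2-\pi\rho\big|\le\delta.\tag{2.4}$$

**Proposition 2.4.** *Let $z_0$ be a non-real interior point of $\Omega$, and let $f$ be supported in $\{|\zeta|<R\}$. There is a function $\vartheta$, depending only on $f,R,\rho$, with $\vartheta(\delta)\to0$ as $\delta\to0$, such that for every fixed $m\ge1$,*
$$\limsup_{N\to\infty}\Big(\big|\mathbb Ee^{-\Xi_{N,z_0}(f)}-\mathbb Ee^{-\mathrm{Gin}_\rho(f)}\big|-\mathbb P(Y\text{ is not }\delta\text{-flat at }z_0)\Big)\le\vartheta(\delta).$$

### 2.4. Proof of Theorem 2.1

Take $\rho=\rho_d(z_0)$. We first show that (2.4) holds if
$$\int_{|\zeta|<4R}\big(|X(\zeta)-\pi\rho|+\|K(\zeta)\|^2\big)d\zeta\le\delta'\tag{2.5}$$
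for a sufficiently small $\delta'$. The first part is the usual rescaling argument for holomorphic curves.

Let $\zeta_1$ maximize $(4R-|\zeta|)\|K(\zeta)\|$, and put $M=\|K(\zeta_1)\|$. On the disc about $\zeta_1$ of radius $s=\min\{(4R-|\zeta_1|)/2,\,1/(10M)\}$ we have $\|K\|\le2M$. There $L$ is the graph over $L(\zeta_1)$ of a holomorphic map whose derivative has norm comparable to $\|K\|$. The square of that norm is subharmonic, so $M^2s^2\lesssim\delta'$. For small $\delta'$ this forces $s=(4R-|\zeta_1|)/2$. Hence $\|K\|\lesssim\sqrt{\delta'}$ on $|\zeta|\le2R$.

On this disc, $L$ is therefore the graph of a holomorphic $\Gamma=\sum_{j\ge1}\Gamma_j\zeta^j$ with $\|\Gamma\|\lesssim\sqrt{\delta'}$ and $\|\Gamma'\|_2^2=(1+O(\delta'))X$. The means of $\|\Gamma'\|_2^2$ over the discs of radii $2R$ and $R$ are both $\pi\rho+O(\delta')$. Their difference is
$$\sum_{j\ge2}j(1-4^{1-j})(2R)^{2j-2}\|\Gamma_j\|_2^2 .$$
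So this sum is $O(\delta')$, and (2.4) follows.

By Theorem 2.2, Fubini's theorem and the continuity of translations in $L^1$, we now get, for each $\delta>0$,
$$\lim_{m\to\infty}\limsup_{N\to\infty}\int_\Omega\mathbb P(Y\text{ is not }\delta\text{-flat at }z_0)\,dz_0=0.$$
Integrate Proposition 2.4 over $z_0$, using Fatou's lemma. Then let $m\to\infty$, $\delta\to0$ and $\Omega\uparrow\mathcal A$. ∎

### 2.5. Outline of the paper

Section 3 describes the decomposition of the graph and proves the bound on resolvent entries. Section 4 carries out steps (A) and (B) and proves Theorem 2.2. Section 5 carries out step (C) and proves Proposition 2.4. Appendix A contains the estimates on the limiting tree.

## 3. Basic tools

In Sections 3 and 4 and in the appendix, the entries of $A$ are Poisson variables of mean $d/(N-d)$. Conditioned on having no entry larger than one, this is the original matrix. That event has probability bounded below, so it suffices to prove Theorem 2.2 for the Poisson model.

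### 3.1. Gadgets

A *gadget* is a component of the graph on $V_2$, together with its edges from $V_1$ (in-legs) and its edges to $V_1$ (out-legs). An edge inside $V_1$ also counts as a gadget, with one leg of each kind. Every leg $a$ has an endpoint $v_a\in V_1$.

An in-leg $a$ and an out-leg $b$ of the same gadget contribute $w_{ab}(z)e_{v_a}e_{v_b}^T$ to $Y$. Here $w_{ab}$ is the sum, over directed walks from $a$ to $b$ inside the gadget, of $z^{-(\text{number of visits to }V_2)}$.

Let $\mathfrak F$ record the gadgets but not the endpoints of their legs. Given $\mathfrak F$, the endpoints are independent and uniform in $V_1$. An *$\ell$-path* is a gadget consisting of a directed path of $\ell$ vertices, one in-leg at its start and one out-leg at its end. Its weight is $z^{-\ell}$.

By standard first and second moment bounds for subcritical graphs, the following hold with high probability.

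- Every gadget has size at most $(\log N)^2$ and at most one cycle, and at most $\log N$ gadgets have a cycle.
- For each fixed $q$, the sum of the $q$-th powers of the gadget sizes is $O(N)$.
- For $\ell\le c\log N$, the number of $\ell$-paths is $(1+o(1))\,nd(1-\varepsilon)\lambda^\ell$, where $\lambda=\varepsilon de^{-2d}$.

We condition on such an $\mathfrak F$. The exploration of the graph from a vertex, one gadget per step, is then dominated by a branching process whose offspring law has bounded moments.

Fix a large $\ell$. List the paths of length at least $\ell$ in order of length, as $\ell_1\le\dots\le\ell_{i_*}$. Let $\kappa_i=z^{-\ell_i}$ be their weights and $(u_i,v_i)$ their endpoints. Put
$$Y_i=Y-\sum_{j>i}\kappa_j\big(e_{u_j}e_{v_j}^T-\mathbf J/n^2\big),\qquad t_i=\frac1n\sum_{j>i}|\kappa_j|^2,\qquad\bar\eta_i=\frac mn+t_i .$$
Then $Y_i$ is a martingale ending at $Y$, and
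$$t_0\to t^\ell(z):=d(1-\varepsilon)\sum_{j\ge\ell}(\lambda/|z|^2)^j .$$
For fixed $m$ and large $N$,
$$|\kappa_{i+1}|\lesssim\bar\eta_i^{\,c},\qquad \ell_{i+1}\lesssim\log^2(1/\bar\eta_i).\tag{3.1}$$
For the first bound, use $t_i\gtrsim(\lambda/|z|^2)^{\ell_{i+1}}$ if $\ell_{i+1}<c\log N-1$, and $\bar\eta_i\ge1/n$ otherwise. For the second, use $t_i\lesssim|z|^{-2\ell_{i+1}}$ and $\ell_{i+1}\le(\log N)^2$.

With high probability we also have, for all $i$ and $z\in\Omega$,
$$\|Y_i'\|_4^4\le CN.\tag{3.2}$$
Indeed, all the $Y_i'$ are dominated entrywise by $C\mathbf J/n$ plus a single matrix built from absolute values of weights. The fourth Schatten moment of that matrix is a sum of local quantities with bounded moments.

We also use the $2\times2$ argument
$$\mathbf z=\begin{pmatrix}z&N^{-1/2}\\0&z\end{pmatrix},\qquad Y(\mathbf z)=\begin{pmatrix}Y&N^{-1/2}Y'\\0&Y\end{pmatrix}.$$

### 3.2. Delocalization

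**Lemma 3.1.** *Let $\mathcal Y$ be $Y(z)$ or $Y(\mathbf z)$, with some gadgets omitted and a term $\mathbf c\otimes\mathbf J/n$ added. Suppose that the omitted set, the coefficient $\mathbf c=O(1)$ and $\eta\in[1/n,1]$ are $\mathfrak F$-measurable. For every $p$ there is $k$ such that*
$$\mathbb E\,\mathbf 1_{\mathcal G}\frac{\langle g_j^p\rangle}{(1+g)^p}\le C_p,\qquad\mathbb E\,\mathbf 1_{\mathcal G}\frac{\max|G_{jj'}|^p}{(1+g)^p}\le C_pN^2 .$$
*Here $\mathcal G$ is the event that no ball of radius $k$ in the remaining graph, measured in gadgets, contains two cycles.*

The event $\mathcal G$ has high probability even when no gadget is omitted, by a first moment bound.

*Proof.* Fix $u\in V_1$. Let $\mathcal K$ be the set of vectors $x$ on $V_1$ with
$$\eta\|x\|^2+\eta^{-1}\sum_{v\ne u}|(\mathcal Yx)(v)|^2\le1,\qquad|(\mathcal Yx)(u)|\le1 ,$$
and put $s(v)=\sup_{x\in\mathcal K}|x(v)|$. We claim that, for all large $p$,
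$$\mathbb E\,\mathbf 1_{\mathcal G}\langle s^p\rangle/(1+g)^{p/2}\le C_p.\tag{3.3}$$

This implies the lemma. For a column index $j$ at the vertex $v$, the variational formula for $H_{jj}$ gives $g_j\le s(v)^2$. Next, let $(\tilde x,x)$ be the $j$-th column of $G$, with $j$ at the vertex $u$. Then $\mathcal Yx-i\eta\tilde x$ is supported at $u$ and has norm at most one, and $\eta\|x\|^2+\eta\|\tilde x\|^2=g_j$. Hence $x/(2\sqrt{1+g_j})\in\mathcal K$. Row indices are handled by reversing all edges. The bound on the maximum follows by summing over $u$ and $v$.

To prove (3.3), explore forward from $v$ for $k$ steps. Call an out-leg *terminal* if its gadget is first met at step $k$. We do not reveal the endpoints of terminal legs. Let $M_v$ be one plus the total number of legs of the gadgets met.

Let $x\in\mathcal K$. Solve the $v$-th row of $\mathcal Yx$ for $x(v)$, and iterate until a terminal leg is reached. Each row produces an error $O(1)$, because $|(\mathcal Yx)(v')|\le1$ and $|\langle x\rangle|\le(n\eta)^{-1/2}$. A walk of length $q$ has weight at most $r_0^{-q}$, where $r_0>1$ depends only on $\Omega$. On $\mathcal G$ there are at most two walks of each length to a given place. Therefore
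$$s(v)\le Cr_0^{-k}\sum_{b\text{ terminal}}s(v_b)+CM_v.\tag{3.4}$$

Let $D$ consist of $u$ and the endpoints of all in-legs of the gadgets first met at step $k$. Delete the rows $D$ of $\mathcal Y$. Let $g^D_w$ be the trace of the block of $\eta H$ at the vertex $w$ for the resulting rectangular matrix. Then $s(w)^2\le g_w^D$, and by the rank inequality
$$\langle g^D\rangle\lesssim g+|D|/(n\eta)\lesssim M_v(1+g).$$
The numbers $g^D_w$ do not depend on the endpoints of the terminal legs, and these endpoints are independent and uniform. Let $\xi_v^2$ be the $(p+1)$-st largest of the ratios $g^D_{v_b}/\langle g^D\rangle$, or zero if there is none. By Markov's inequality, conditionally on everything else,
$$\mathbb P(\xi_v>y)\le(M_v/y^2)^{p+1}.$$

Bound the $p$ largest terms in (3.4) by their maximum and the others by means of $\xi_v$. This gives
$$s\le\theta\,\mathcal Ts+\sqrt{1+g}\,Z,\qquad\theta=Cpr_0^{-k},\qquad\mathcal Ts(v)=\max_bs(v_b),$$
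where $Z_v=CM_v^2(1+\xi_v)$ has a bounded $2p$-th moment. If $\theta<1$, iteration yields $s\le\sqrt{1+g}\sum_q\theta^q\mathcal T^qZ$.

The number of ancestors of a vertex within $qk$ steps has second moment at most $C_1^{2qk}$, with $C_1$ independent of $p$ and $k$. By the Cauchy–Schwarz inequality, $\mathbb E\langle(\mathcal T^qZ)^p\rangle\le C_{p,k}C_1^{qk}$. Take $p$ so large that $C_1r_0^{-p}<1/2$, and then $k$ so large that $\theta^pC_1^k<1$. The series converges in $L^p$, which proves (3.3). ∎

The lemma extends to a random absorption $\eta'\asymp\eta$. Indeed $g_j(\eta')\asymp g_j(\eta)$, and the entries of $G$ change by $O(\sqrt{g_jg_{j'}})$.

### 3.3. The initial data

The next lemma is proved in Appendix A.

**Lemma 3.2.** *Fix $\ell$. The quantities $g$, $\varphi/N$ and $X$ of $Y_0(z)$ converge in probability, locally uniformly in $(z,\eta)\in\Omega\times(0,\infty)$, to deterministic continuous functions $g^\ell$, $\varphi^\ell$ and $X^\ell$. For $\ell\ge C$ and $\eta\le1/C$,*
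$$c\le g^\ell\le C,\qquad\big|\varphi^\ell+\varepsilon\log|z|^2-2U\big|\lesssim\eta+e^{-c\ell}.\tag{3.5}$$
*Moreover, $\Delta U\ge c$ on $\Omega$ in the sense of distributions.*

In terms of the singular values $\sigma$ of $Y_0$, we have $g-\eta\partial_\eta g=2\langle\eta^3(\sigma^2+\eta^2)^{-2}\rangle$. The singular values above $B\eta$ contribute at most $2g(B\eta)/B$ to $g(\eta)$. Taking $B$ large, we see from (3.5) that for small $\eta$, with high probability,
$$\eta\partial_\eta g\le(1-3c_1)g,\tag{3.6}$$
where $c_1\in(0,1/4)$ does not depend on $\ell$ or $\eta$.

Since $\eta/g^\ell$ is strictly increasing, the equation $\eta=t^\ell(z)g^\ell(z,\eta)$ has a unique solution $\eta^\ell(z)\asymp t^\ell(z)$. We write $\bar g^\ell$, $\bar\varphi^\ell$ and $\bar X^\ell$ for the three limits evaluated at $(z,\eta^\ell(z))$.

## 4. The local law

### 4.1. The doubled matrix

Quantities attached to $Y(\mathbf z)$ carry a hat. Its plane is $\hat L=\{(\xi+K\xi',\xi'):\xi,\xi'\in L\}$. Computing the Gram determinant and the projection gives
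$$\hat\varphi=2\varphi+\Theta,\qquad\hat P-P\otimes I=\begin{pmatrix}Q_1&Q_0\\Q_0^*&-Q_2\end{pmatrix},\tag{4.1}$$
where $Q_0=K(1+K^*K)^{-1}$, $Q_1=Q_0K^*$ and $Q_2=K^*Q_0$. We have $0\le Q_1,Q_2\le1$, $Q_0Q_0^*\le Q_1$, $Q_0^*Q_0\le Q_2$, and
$$\operatorname{Tr}Q_1=\operatorname{Tr}Q_2\le\Theta,\qquad|(Q_0)_{jj}|^2\le\eta g_j(Q_1+Q_2)_{jj}.\tag{4.2}$$
The last bound holds because $Q_0=(1-P)Q_0P$ and one of $P_{jj}$, $1-P_{jj}$ equals $\eta g_j$. By (2.1), the entries of $\hat G-G\otimes I$ are those of $\hat P-P\otimes I$ divided by $\eta$, up to phases and reordering.

Let $\mathbf g=g+\Delta$ and $\tilde{\mathbf g}=g+\tilde\Delta$ be the averages of the $2\times2$ diagonal blocks of $\operatorname{Im}\hat G$ over the column and the row indices. From (4.2) and $\operatorname{Tr}Q_0=0$,
$$|\Delta_{aa}|+|\tilde\Delta_{aa}|\lesssim\frac\Theta{n\eta},\qquad\Delta_{12}=\tilde\Delta_{12},\qquad|\Delta_{12}|^2\lesssim\frac{g\Theta}{n\eta}.\tag{4.3}$$

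### 4.2. The flow

**Proposition 4.1.** *Let $\ell$ be large, $m\ge m_0(\ell)$, $N\ge N_0(\ell,m)$ and $z\in\Omega$. With probability at least $1-e^{-c\ell}$, the matrix $Y(z)$ with $\eta=m/n$ satisfies*
$$|g-\bar g^\ell|+|\varphi/N-\bar\varphi^\ell|\le e^{-c\ell},\qquad\Theta\ge\bar X^\ell-e^{-c\ell}(1+\bar X^\ell).$$

*Proof.* **Step 1: choice of the absorption.** Let $a>0$ be small, and put
$$\tau_i=\frac{|\kappa_{i+1}|^2}{n\bar\eta_i},\qquad\omega_i=\bar\eta_i^{\,a}+(n\bar\eta_i)^{-a}.$$
Comparison with an integral gives
$$\sum_i\omega_i\tau_i\lesssim\epsilon:=t_0^a+m^{-a},\tag{4.4}$$
and $\epsilon\le e^{-c\ell}$ for large $m$.

We attach an absorption $\eta_i$ to $Y_i$. At $(Y_i,\eta_i)$ we evaluate $g$, $y=\eta\partial_\eta g$ and the mismatch
$$\chi=(\eta_i-m/n-gt_i)/\eta_i.$$
Choose $\eta_0$ so that $\chi=0$. Then $\eta_0\to\eta^\ell$ in probability. For a large constant $C_2$, define
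$$\eta_{i+1}=\eta_i-\gamma|\kappa_{i+1}|^2/n,\qquad\gamma=g+C_2\chi .$$
Let $g^\circ$ be the initial value of $g$. We stop as soon as one of the conditions
$$|g-g^\circ|\le c_1g^\circ,\qquad y\le(1-2c_1)g^\circ,\qquad|\chi|\le\omega_i\tag{4.5}$$
fails. Before that time $\eta_i\asymp\bar\eta_i$. Below we drop the index $i$, write $\mathrm d$ for an increment, and condition expectations on the past.

**Step 2: one step.** Put $\kappa=\kappa_{i+1}$, with endpoints $u,v$. Let $G$ be the resolvent of the *intermediate pair* $(Y_i-\kappa\mathbf J/n^2,\eta_{i+1})$. Its values of $g$ and $y$ differ from those at time $i$ by $O(\omega^2)$. Let $h$ be the block of $G$ at the row index $u$ and the column index $v$:
$$h=\begin{pmatrix}ig_u&b\\\bar b&ig_v\end{pmatrix},\qquad w=\begin{pmatrix}0&\kappa\\\bar\kappa&0\end{pmatrix}.$$
The Ward identity gives $\mathbb E|b|^2\lesssim1/(n\eta)$. Adding $\kappa e_ue_v^T$ increases $\varphi$ by
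$$\Psi(h)=\log\det(1+wh)=2\operatorname{Re}(\kappa\bar b)-\operatorname{Re}(\kappa\bar b)^2+|\kappa|^2g_ug_v+\Psi_3(h),\tag{4.6}$$
where $\Psi_3$ vanishes to third order.

Fix $\delta>0$ much smaller than the exponent in (3.1). Call the step *good* if $\|h\|\le\eta^{-\delta}$. On a good step, $\Psi_3$ and its first two derivatives are $O(|\kappa|^3\eta^{-3\delta})$. On any step they are $O(|\kappa|^3\eta^{-C})$. Indeed $(1+wh)^{-1}=1-wh_+$, where $h_+$ is a block of the new resolvent, so this inverse has norm $O(1/\eta)$.

Call the time *early* if $\bar\eta\ge N^{-a_0}$ and *late* otherwise, where $a_0$ is a small constant. We also stop if (3.2) or $\mathcal G$ fails for the present gadgets. At late times we further stop if
$$\max|G_{jj'}|>N^{\delta a_0/2}(1+g)$$
for the intermediate matrix or for its double. By Lemma 3.1, these additional rules stop the process with probability $o(1)$. All late steps are then good.

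At early times, let $\beta$ be the conditional probability of a bad step. By Lemma 3.1 and the bound on $\mathbb E|b|^2$, the mean of $\beta$ before stopping is $O(\bar\eta^{D})$. Here $D$ is as large as we wish, provided $a_0$ is small. In each estimate below, bad steps add an error of the same form, with the power of $\omega$ replaced by $\eta^{-C}(\sqrt\beta+N^{-1})$. After taking expectations these errors are smaller than the displayed ones, so we omit them from the formulas.

Now expand the state at time $i$ around the intermediate pair. The term $\kappa\mathbf J/n^2$ has norm $|\kappa|/n$, and to first order it contributes the mean of the linear term of (4.6). Thus, at $\eta=\eta_{i+1}$,
$$\varphi(Y_{i+1},\eta)-\varphi\big(Y_i,\eta+\gamma|\kappa|^2/n\big)=\Psi(h)-2\mathbb E\operatorname{Re}(\kappa\bar b)-2\gamma g|\kappa|^2+O(\tau\omega^2).\tag{4.7}$$
The error collects the second order terms, which are $O(|\kappa|^2/(n\eta)^2+|\kappa|^4/(n\eta))$. By (4.6) and the independence of $u$ and $v$, the expression (4.7) has
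$$\text{mean }\ |\kappa|^2(g^2-2\gamma g)+O(|\kappa|^2\omega^2),\qquad\text{variance }\ O(|\kappa|^2\omega^4).\tag{4.8}$$

We may apply $\eta\partial_\eta$ once or twice to (4.7) and (4.8), with $\gamma$ held fixed. This is because, for $q\ge1$, the entries of $\eta^qG^{q+1}$ are bounded by $\sqrt{g_jg_{j'}}$ and its Hilbert–Schmidt norm is bounded by $\|G\|_2$.

**Step 3: the scalar quantities.** Put $\tau'=|\kappa|^2/(n\eta)\asymp\tau$. Differentiating (4.8) gives
$$\mathbb E\,\mathrm dg=(g-\gamma)y\,\tau'+O(\omega^2\tau),\qquad\mathbb E\,\mathrm dy=(y^2-\gamma y)\tau'+O(\omega\tau),$$
and both increments have second moment $O(\omega^4\tau)$. From the definition of $\chi$,
$$\mathbb E\,\mathrm d\chi=-\big[C_2(1-ty/\eta)-O(1)\big]\chi\,\tau'+O(\omega^2\tau),\qquad\mathbb E(\mathrm d\chi)^2\lesssim\omega^4\tau,$$
where the term $O(1)$ does not depend on $C_2$.

By (4.5) we have $ty/\eta\le1-c_1/2$. Also $\omega$ changes by a factor $1+O(\tau)$ in one step. So for large $C_2$, the process $(\chi/\omega)^2$ has drift at most $C\omega\tau$. The same is true of $(y-(1-3c_1)g^\circ)_+^2$, because $y^2-\gamma y\le0$ where this process is nonzero. Both processes start at zero, the second by (3.6). Finally, $g$ has drift $O(\omega\tau)$.

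By (4.4) and the maximal inequality, the following holds with probability $1-O(\sqrt\epsilon)$: the process is never stopped, and $|g-g^\circ|\le\sqrt\epsilon$ throughout. By (4.8), the total change of $\varphi/N$ is $O(t_0)$, outside an event of probability $O(\sqrt\epsilon)$.

**Step 4: a lower bound for $\Theta$.** Let $\Theta_0$ be the initial value. By (3.2),
$$\|K\|_4^4\lesssim\eta^{-4}/N,\tag{4.9}$$
so $\Theta_0\to\bar X^\ell$. Put $\Lambda=1+\Theta_0$. We may assume $m\ge\Lambda^4$. Suppose first that $\Theta\le3\Lambda$.

The doubled weight is $\kappa\mathbf k$, where $\mathbf k-I$ is strictly upper triangular and of size $O(\ell_{i+1}N^{-1/2})$. Let $\hat h$ be the $4\times4$ block of $\hat G$ at $u,v$, multiplied by $\operatorname{diag}(I,\mathbf k)$ on the left and by its adjoint on the right. The step increases $\hat\varphi$ by $\Psi(\hat h)$, with $w\otimes I$ in place of $w$. The analogue of (4.7) holds, with the same error.

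Write $\hat h=h\otimes I+B'+B''$, where $B'$ is diagonal and $B''$ is off-diagonal in the factor $\mathbb C^2$. Let $B_{uv}$ be the $(u,v)$ block of $B'+B''$, and put $\mathcal B=\|B'\|+\|B''\|^2$. By (4.1), (4.2) and (3.1),
$$\mathbb E\|B_{uv}\|^2\lesssim\frac\Lambda{(n\eta)^2},\qquad\mathbb E\,\mathbf 1_{\rm good}\,\mathcal B\lesssim\eta^{-2\delta}\frac\Lambda{n\eta}.\tag{4.10}$$
At late times, $\|\hat h\|\lesssim\eta^{-\delta}$ by the stopping rule. At early times, (4.9) gives $\|B'+B''\|\lesssim\eta^{-C}N^{-1/4}$ and $\mathbb E\mathcal B^2\lesssim\eta^{-C}N^{-2}$. These two bounds account for the bad steps as described in Step 2.

We compute the mean of $\mathrm d\Theta=\mathrm d\hat\varphi-2\,\mathrm d\varphi$ term by term from (4.6).

- The linear terms cancel against their subtracted means.
- The terms quadratic in $b$ differ by $O\big(|\kappa|^2(|b|\|B_{uv}\|+\|B_{uv}\|^2)\big)$, which has mean $O(\tau\Lambda(n\eta)^{-1/2})$.
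- The function $\Psi_3$ is invariant under conjugation by $\operatorname{diag}(1,-1)$ in $\mathbb C^2$, so it is even in $B''$. The remainders therefore differ by $O(|\kappa|^3\eta^{-3\delta}\mathcal B)$, which has mean $O(\tau\omega^2\Lambda)$.
- The remaining terms, including the change of $\eta$, are evaluated by (4.3) and (3.1):
$$|\kappa|^2\big[\operatorname{Tr}(\mathbf k\mathbf g\mathbf k^*\tilde{\mathbf g})-2g^2-\gamma\operatorname{Tr}(\Delta+\tilde\Delta)\big]=|\kappa|^2\big[(g-\gamma)\operatorname{Tr}(\Delta+\tilde\Delta)+2|\Delta_{12}|^2\big]+O(\tau\omega^2\Lambda).$$

The term $2|\Delta_{12}|^2$ need not be small, but it is nonnegative. Since $|g-\gamma|\lesssim\omega$, we obtain
$$\mathbb E\,\mathrm d\Theta\ge-C\tau\omega\Lambda,\qquad\mathbb E(\mathrm d\Theta)^2\lesssim\tau\omega^2\Lambda.\tag{4.11}$$
The second bound follows from (4.10) and
$$|\Psi(\hat h)-\Psi(h\otimes I)|\lesssim|\kappa|\|B_{uv}\|+|\kappa|^2\eta^{-2\delta}\mathcal B,$$
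together with $\mathcal B\lesssim\eta^{-2\delta}$ on good steps.

If instead $\Theta>3\Lambda$, one step cannot bring $\Theta$ below $2\Lambda$. The passage to the intermediate pair changes it by a small multiple of $1+\Theta$. The new edge changes it by $O(\log N)$ in any case. If $\Theta\le(\log N)^2$, the bounds on $\hat h$ just used still apply, and the change is small.

Let $F$ be concave and nondecreasing, with $F(x)=x$ for $x\le\Lambda$, $F$ constant on $[2\Lambda,\infty)$ and $|F''|\lesssim1/\Lambda$. Then the bounds (4.11) hold for $F(\Theta)$ at every step. By (4.4), the final value of $\Theta$ is at least $\Theta_0-\sqrt\epsilon\Lambda$ with probability $1-O(\sqrt\epsilon)$.

**Step 5: conclusion.** At the last step $Y_{i_*}=Y$ and $t=0$, so $\eta_{i_*}=(1+O(\epsilon))m/n$ by (4.5). Replacing $\eta_{i_*}$ by $m/n$ multiplies $g$ and $\Theta$ by $1+O(\epsilon)$, and changes $\varphi$ by $O(m)$. Lemma 3.2 identifies the initial values. ∎

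### 4.3. Proof of Theorem 2.2

The bound (2.3) follows from Proposition 4.1 and (3.5). In the rest of the proof, $o(1)$ refers to the limits $N\to\infty$, then $m\to\infty$, then $\ell\to\infty$. Expectations are restricted to the high probability event on which $\mathfrak F$ is as in Section 3.1 and $\|A\|_2^2\lesssim N$. Fix a smooth, compactly supported $\psi\ge0$ on $\Omega$, and put $I_\psi=\int2U\,\partial\bar\partial\psi\,dz$. We show that
$$\mathbb E\int\psi X\,dz=I_\psi+o(1),\qquad\int\psi\bar X^\ell dz=I_\psi+o(1).\tag{4.12}$$

The function $\varphi+\log|\det(z-A_{22})|^2$ is the logarithm of a weighted sum of squared moduli of minors of $A-z$, so it is subharmonic on $\mathbb C$. It is at most $CN$ on bounded sets. It is at least $\log|\det(A-z)|^2$, whose mean over the unit circle is nonnegative. Hence $\varphi/N$ is bounded in $L^2(\Omega)$. By Proposition 4.1 and (3.5), it converges in mean in $L^1(\Omega)$ to $2U-\varepsilon\log|z|^2$. Integration by parts gives the first identity in (4.12).

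For the second, note that the final value of $g$ does not depend on $\ell$. So Proposition 4.1 shows that the continuous functions $\bar g^\ell$ converge uniformly as $\ell\to\infty$. Therefore $\eta^\ell=t^\ell\bar g^\ell$ is constant, up to a factor $1+o(1)$, on discs of radius $\ell^{-2}$. Decompose $\psi=\sum_q\psi_q$ by a partition of unity on this scale, with $\sum_q\|\Delta\psi_q\|_{L^1}\lesssim\ell^4$. With suitable constants $\eta_q\le e^{-c\ell}$,
$$\int\psi\bar X^\ell dz=(1+o(1))\sum_q\int\varphi^\ell(z,\eta_q)\,\partial\bar\partial\psi_q\,dz=(1+o(1))\big(I_\psi+O(\ell^4e^{-c\ell})\big),$$
by (3.5). This proves (4.12).

Proposition 4.1 gives $\mathbb E(\bar X^\ell-\Theta)_+\le2e^{-c\ell}(1+\bar X^\ell)$. Together with $\Theta\le X$ and (4.12), this yields
$$\mathbb E\int\psi\big(|X-\bar X^\ell|+X-\Theta\big)dz=o(1).$$
Since $X$ does not depend on $\ell$, the sequence $\bar X^\ell$ is Cauchy in $L^1_{\rm loc}$. Call its limit $\pi\rho_d$. By (4.12), $\rho_d=(2\pi)^{-1}\Delta U$, and $\rho_d\ge c$ by Lemma 3.2.

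Finally, $X-\Theta$ is the sum of $\sigma^2-\log(1+\sigma^2)$ over the singular values $\sigma$ of $K$. Hence $\|K\|^2\le\delta+C_\delta(X-\Theta)$ for every $\delta>0$. This proves (2.2). ∎

## 5. Comparison with a Cauchy perturbation

### 5.1. Cauchy matrices

Let $\mathsf C=Z_2^{-1}Z_1$, where $Z_1,Z_2$ are independent $n\times n$ matrices of standard complex Gaussians. Its singular value decomposition is
$$\mathsf C=\sum_jns_j\,x_jy_j^*,\qquad s_1\ge s_2\ge\cdots,$$
where $(x_j)$ and $(y_j)$ are Haar orthonormal bases, independent of each other and of $(s_j)$. Write $s_I=\prod_{j\in I}s_j$. For orthonormal bases $(u_a)$, $(v_a)$ and index sets with $|I|=|S|$, put
$$M_{IS}=\det(\sqrt n\,u_a^*x_j)_{a\in S,j\in I}\ \det(\sqrt n\,y_j^*v_a)_{j\in I,a\in S}.$$

**Lemma 5.1.** *(i) The variables $\sup_jj^{3/4}s_j$ are tight, uniformly in $n$.*

*(ii) Let $x_j,y_j$ be as above, or let them be independent centred vectors with covariance $I/n$. Then the $M_{IS}$ are orthogonal, and $\mathbb E|M_{IS}|^2\le q^{2q}$ for $|I|=q$.*

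*(iii) Suppose that $s_j\le Bj^{-3/4}$ and $\sum_{|S|=q}|c_S|^2\le B^q/q!$ are deterministic. Then $\sum s_Ic_SM_{IS}$ has second moment at most $C_B$. The terms with $I\not\subset\{1,\dots,k\}$ contribute $o(1)$ as $k\to\infty$, uniformly in $n$.*

*Proof.* (i) With high probability $\|Z_1\|\le3\sqrt n$. Delete $j$ rows of $Z_2$ and use interlacing and the mean of the inverse Wishart matrix. This gives $\mathbb E\sum_{i>j}\sigma_i(Z_2^{-1})^2\le n/j$, so $\mathbb E\sigma_{2j}(Z_2^{-1})^2\le n/j^2$. Apply Markov's inequality along dyadic $j$. For $j=1$, use the tightness of $\|Z_2^{-1}\|/\sqrt n$ [12].

(ii) In the Haar case, orthogonality follows from invariance under phases, and each determinant has second moment $n^q/\binom nq\le q^q$. In the independent case, the products $\bigwedge_{j\in I}\sqrt nx_j$ are uncorrelated for different $I$, and each has covariance $q!$ times the identity.

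(iii) Since $\prod_{j\in I}j\ge q!$, we have $\sum_{|I|=q}\prod_{j\in I}j^{-3/2}\le C^q(q!)^{-5/4}$. So the terms of order $q$ contribute at most $C_B^q(q!)^{-1/4}$. The last claim follows by dominated convergence. ∎

**Lemma 5.2.** *Suppose that deterministic maps $\Gamma=\Gamma_n$ satisfy (2.4) with $\delta=\delta_n\to0$. Then the zeros of $\det(1+\mathsf C\Gamma(\zeta))$ in $\{|\zeta|<R\}$ converge in law to $\mathrm{Gin}_\rho$.*

*Proof.* Pass to a subsequence along which $(s_j)$ converges in law. We have
$$\det(1+\mathsf C\Gamma)=\sum_Is_I\det(n\,y_i^*\Gamma x_j)_{i,j\in I}.$$
By the Cauchy–Binet formula this is a series as in Lemma 5.1(iii), with $c_S$ a product of singular values of $\Gamma$. So these functions are tight, and they may be truncated to $I\subset\{1,\dots,k\}$.

For fixed $i,j$, the variable $ny_i^*(\Gamma-\zeta\Gamma'(0))x_j$ has second moment at most $\delta^2$. We have $\|\Gamma'(0)\|\to0$ and $\|\Gamma'(0)\|_2^2\to\pi\rho$. By the central limit theorem, the variables $ny_i^*\Gamma'(0)x_j$ converge to independent complex Gaussians of variance $\pi\rho$.

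The functions therefore converge in law, locally uniformly, to a limit that equals one at the origin and does not depend on the choice of $\Gamma_n$. By Hurwitz's theorem the zeros converge as well.

To identify the limit, take $\Gamma=\zeta\sqrt{\pi\rho/n}\,I$. The zeros are then the eigenvalues of $-\sqrt{n/(\pi\rho)}\,\mathsf C^{-1}$. By [18], the eigenvalues of $\mathsf C^{-1}$ are determinantal, with kernel $(1+z\bar z')^{n-1}$ relative to the measure $\frac n\pi(1+|z|^2)^{-n-1}dz$. After rescaling, this converges to the kernel of $\mathrm{Gin}_\rho$. ∎

### 5.2. Planting

We return to the Bernoulli model.

**Lemma 5.3.** *Fix a finite gadget that is a tree. Build a copy of it on uniformly chosen isolated vertices of $V_2$, and attach its legs to independent uniform vertices of $V_1$. This changes the law of the graph by $o(1)$ in total variation.*

*Proof.* Let the gadget have $q$ vertices. We may ignore the event that two legs have the same endpoint. Let $\mathcal I$ be the number of isolated vertices in $V_2$, and $\mathcal Z$ the number of copies of the gadget with distinct endpoints.

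Sum over the copy that was planted. The likelihood ratio of the new law to the old one is $c_N\mathcal Z\mathcal I^{-q}(1+o(1))$, with $c_N$ deterministic. By a second moment bound, $\mathcal I/N$ and $\mathcal Z/N$ converge in probability to positive constants. This holds under both laws, since planting changes $\mathcal I$ and $\mathcal Z$ by $O(1)$. So the likelihood ratio is asymptotically constant under both laws, and the constant must be one. ∎

Isolated vertices of $V_2$ do not contribute to $Y$. Planting therefore adds to $Y$ an independent copy of the contribution of the gadget. By iteration, the lemma also applies to finitely many gadgets, chosen at random from a fixed finite list.

### 5.3. Proof of Proposition 2.4

Fix $m$ and condition on a $\delta$-flat $Y$. Write $x\mapsto(\eta x,Y(\zeta)x)$ as a holomorphic isomorphism onto $L(0)$ followed by $1+\Gamma(\zeta)$. Let $f_0(\zeta)$ be the determinant of this isomorphism in orthonormal bases. Then
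$$e^{\varphi(\zeta)}=|f_0(\zeta)|^2\det(1+\Gamma^*\Gamma)\asymp|f_0(\zeta)|^2 .$$
For a perturbation $E$, put $F_E(\zeta)=\det(Y(\zeta)+E)/f_0(\zeta)$.

**Step 1: the expansion.** Let $Y(\zeta)=\sum_a\sigma_au_av_a^*$, and put $\pi_a=\eta^2/(\sigma_a^2+\eta^2)$. We have $\sum_a\pi_a=mg(\zeta)\lesssim m$ on the whole disc. This follows from $g(0)\le C_0$, (2.1) and $\|P(\zeta)-P(0)\|_2\lesssim1$.

For $E=\sum_jms_jx_jy_j^*$, the Cauchy–Binet formula gives
$$F_E(\zeta)=\sum_{|I|=|S|}s_Ic_SM_{IS},\qquad|c_S|^2\asymp\prod_{a\in S}\pi_a\prod_{a\notin S}(1-\pi_a),\tag{5.1}$$
with coefficients $c_S$ that do not depend on $E$. Thus $\sum_{|S|=q}|c_S|^2\lesssim(Cm)^q/q!$, and Lemma 5.1 applies.

**Step 2: the Cauchy perturbation.** Take $E=\eta\mathsf C$, which has the form just considered. The $n\times2n$ Gaussian matrix $(Z_1,Z_2)$ restricts to independent Gaussian matrices $Z_1'$ on $L(0)$ and $Z_2'$ on $L(0)^\perp$. Hence
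$$F_{\eta\mathsf C}(\zeta)=\frac{\det Z_1'}{\det Z_2}\det\big(1+Z_1'^{-1}Z_2'\Gamma(\zeta)\big).$$
By Lemma 5.2, the Laplace functional of its zeros is within $\vartheta(\delta)+o(1)$ of that of $\mathrm{Gin}_\rho$.

By (5.1), the functions $F_{\eta\mathsf C}$ are tight. In the singular bases of $Y(0)$, the $a$-th column of $Z_1'$ is $\sqrt{\pi_a}$ times that of $Z_1$ plus $\sqrt{1-\pi_a}$ times that of $Z_2$. So the pair $(Z_1',Z_2)$ is exchangeable, and $|F_{\eta\mathsf C}(0)|$ has the same law as its reciprocal. In particular it is bounded away from zero in probability.

**Step 3: hubs.** Every $w\notin[0,\infty)$ has a power with nonpositive real part. It is therefore a root of a nonzero polynomial with nonnegative coefficients. Multiply such polynomials for $w=z_0^{-1}$ and $w=z_0^{-2}$, and normalize. We obtain a bounded random integer $\mathcal L\ge0$ with
$$\mathbb Ez_0^{-\mathcal L}=\mathbb Ez_0^{-2\mathcal L}=0.$$
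For a large integer $b$, put $\varsigma=\mathbb E|z_0|^{-2(b+\mathcal L)}$.

A *hub* is a gadget with a central vertex, some incoming directed paths and the same number of outgoing ones. Each of these arms ends in one leg. We give the arms independent lengths distributed as $b+\mathcal L$.

Sample $(s_j)$ from the Cauchy matrix, independently of the graph. By Lemma 5.1(i) we may assume $s_j\le Bj^{-3/4}$. For each $j\le k$, plant a hub with $\lfloor ms_j|z_0|/\varsigma\rfloor$ arms of each kind. At $z=z_0$, a hub adds to $Y$ the matrix
$$z_0^{-1}\Big(\sum_{\text{in-arms}}z_0^{-\text{length}}e_{\text{endpoint}}\Big)\Big(\sum_{\text{out-arms}}z_0^{-\text{length}}e_{\text{endpoint}}\Big)^T .$$
The total perturbation is thus $E=\sum_{j\le k}ms_j'x_jy_j^*$, with $0\le s_j-s_j'\lesssim\varsigma$. The vectors $x_j,y_j$ are independent and centred. They have covariance $I/n$, and $\mathbb Ex_jx_j^T=\mathbb Ey_jy_j^T=0$. Each is a sum of independent terms.

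At $z=z_0+\zeta/\sqrt N$, each vector changes by $N^{-1/2}$ times a vector whose second moment matrix is at most $C_{k,b}I/n$. The determinant is affine in each vector. By the expansion (5.1), this changes $F_E(\zeta)$ by $o(1)$ in $L^2$, uniformly in $\zeta$. We may therefore keep $E$ fixed.

**Step 4: comparison.** By Lemma 5.1, the functions $F_E$ are tight, uniformly in $k$ and $b$. In view of Step 2 and Hurwitz's theorem, it suffices to prove the following: at any finite set of points $\zeta$, the joint laws of $F_E$ and $F_{\eta\mathsf C}$ can be made arbitrarily close by a choice of $k$ and $b$.

First truncate (5.1) to $I\subset\{1,\dots,k\}$, with $k$ large. Next, take $m'\gg m$ and $\eta'=m'/n$. By (2.3) and Lemma 3.1, with probability close to one, we have at each of the chosen points
$$g(\eta')\le C_0,\qquad\langle g_j(\eta')^2\rangle\le C' .$$
Then at most $2C_0m'$ singular values are below $\eta'$, and
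$$\sum_{\sigma_a>\eta'}\pi_a\le2C_0m^2/m'.$$
By orthogonality, the terms of (5.1) in which $S$ contains an index with $\sigma_a>\eta'$ are negligible when $m'$ is large.

What remains is a polynomial of bounded degree, with bounded coefficients, in boundedly many variables $\sqrt{ns_j'}\,u_a^*x_j$ and $\sqrt{ns_j'}\,y_j^*v_a$. For $\sigma_a\le\eta'$, each squared entry of $u_a$ or $v_a$ is at most $2\eta'$ times the corresponding $g_j(\eta')$. Hence
$$n\sum_v\big(|u_a(v)|^4+|v_a(v)|^4\big)\lesssim C'm'^2.$$
Lyapunov's central limit theorem applies as $b\to\infty$, uniformly in $n$. The variables are jointly close to circular complex Gaussians. For Haar vectors they are also asymptotically Gaussian, with the same covariance. This proves the claim.

By Lemma 5.3, the zeros of the planted determinant have asymptotically the same law as the zeros of $\det Y$. These are the points of $\Xi_{N,z_0}$ in the disc. ∎

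## Appendix A. Proof of Lemma 3.2

### A.1. Convergence and the cavity equations

The graph without the long paths converges locally, in probability, to a unimodular tree. This is the directed Poisson$(d)$ tree in which each vertex has type 2 with probability $\varepsilon$, and from which the paths of length at least $\ell$ are deleted. We allow $\ell=\infty$. We also allow $\varepsilon=0$, which gives the *pure tree* and the law $\nu_z$.

Convergence of $g$, $\varphi/N$, $X$ and the empirical law of the $g_j$ follows as in [6]. Delete the rows and columns that meet a large gadget or many legs, and drop the rank-one term of $Y_0$. This perturbation has small rank and is small in the normalized fourth Schatten norm. It therefore changes these quantities little at fixed $\eta$. What remains is a bounded matrix with local entries, and polynomial approximation applies. Schatten bounds on the $z$-derivatives, as in (3.2), give equicontinuity.

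By the Schur complement formula, $G$ is a compression of the inverse of the Hermitization of the whole graph, with absorption $\eta$ on $V_1$ and $0$ on $V_2$. Put $r=|z|$. On the tree this Hermitization is a weighted bipartite tree. Each vertex has a row copy and a column copy, joined by a *diagonal* edge of weight $r$. An edge $u\to v$ joins the row copy of $u$ to the column copy of $v$, with weight one. The Schur complement formula gives
$$g_x=\Big(\eta_x+\sum_{y\sim x}w_{xy}^2\mu_{y\to x}\Big)^{-1},$$
where the message $\mu_{x\to y}$ is given by the same formula with $y$ omitted from the sum.

For an edge $e=xy$, the number $p_e=w_e^2\mu_{y\to x}g_x$ is symmetric in $x$ and $y$, and
$$\sum_{e\ni x}p_e=1-\eta_xg_x,\qquad p_e(1-p_e)=w_e^2g_xg_y.\tag{A.1}$$
The value $a$ of $g$ at the column copy of the root $o$ satisfies
$$a=\frac1{\beta+r^2/\alpha},\qquad\alpha=\eta_o+\sum_{\text{out-neighbours}}a_i,\qquad\beta=\eta_o+\sum_{\text{in-neighbours}}b_j,\tag{A.2}$$
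where $a_i$ and $b_j$ are the incoming messages. Reversing all edges exchanges their laws. For a root of type 1, the variables $\alpha$ and $\beta$ are independent.

### A.2. Bounds on $g$

We argue by contradiction along a sequence with $\eta\to0$, $\ell\to\infty$ and $r$ convergent.

*Lower bound.* Suppose $g\to0$. Then $\beta\to0$ in probability, because messages from vertices of type 2 are bounded by finite weighted sums of messages from vertices of type 1. Put $q=\mathbb E\min(a,1)>0$ and $d_1=d(1-\varepsilon)$. By (A.2), $\min(a,1)\ge\min(\alpha,1)/(r^2+\beta)$. Keeping only the neighbours of type 1 in $\alpha$, we get
$$q\ge(r^{-2}-o(1))(d_1q-d_1^2q^2/2).$$
This contradicts $q\to0$ and $d_1>r^2$.

*Upper bound.* Suppose $g\to\infty$. Pass to a limit law of $a$ on $[0,\infty]$. The right side of (A.2) is continuous on $[0,\infty]^2$, and deletions become rare. So both types have the same limit law, and it solves (A.2) on the pure tree with $\eta=0$.

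By Lemma 3.1 and the Paley–Zygmund inequality, $\pi_\infty=\mathbb P(a=\infty)$ is positive. With $\pi_+=\mathbb P(a>0)$, equation (A.2) gives
$$\pi_\infty=(1-e^{-d\pi_\infty})e^{-d\pi_+},\qquad\pi_+=(1-e^{-d\pi_+})e^{-d\pi_\infty}.$$
The function $(e^{dx}-1)/x$ therefore takes the same value at $\pi_\infty$ and $\pi_+$, so these are equal. Put $s=d\pi_\infty>0$ and $\theta=e^{-s}$. Then $\pi_\infty=\theta(1-\theta)$.

Along the sequence, call a message *large* if it exceeds a threshold $B$. Let $B\to\infty$ so slowly that large messages correspond to infinite ones in the limit, and messages in $[\sqrt B,B]$ have probability $o(1)$. A row copy receives asymptotically a Poisson$(s)$ number of large messages from out-neighbours. Independently, it receives a large message along its diagonal edge with probability $\theta$. So it receives at least two large messages with probability $(1-\theta)(1-s\theta)+o(1)$.

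At such a copy, the edges carrying large messages have total $p_e$-mass $1-o(1)$, outside an event of probability $o(1)$. The column copy at the other end of any of these edges receives only messages of size $O(1/B)$. Column copies with this property have probability $\pi_\infty+o(1)$, and by (A.1) each carries mass at most one. The mass transport principle [2] gives
$$(1-\theta)(1-s\theta)\le\theta(1-\theta).$$
This says $e^s\le1+s$, which is false.

Hence $c\le g^\ell\le C$. The same proof applies to the pure tree.

### A.3. The potential

Put $U_\eta=\frac12\int\log(x^2+\eta^2)\,d\nu_z$. The bound on $g$ for the pure tree shows that $U$ is finite and $|U_\eta-U|\lesssim\eta$.

Let $\Phi(\eta,\eta')$ be the limit of $N^{-1}\log|\det|$ for the Hermitization of $A-z$ with absorption $\eta$ on $V_1$ and $\eta'$ on $V_2$. The modulus of this determinant is a polynomial in the absorptions with nonnegative coefficients. So
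$$2U\le\Phi(\eta,\eta')\le2U_\eta\qquad\text{for }0<\eta'\le\eta.$$
On a tree gadget, the inverse of $z-A_{22}$ has norm at most a constant times the size of the gadget. The Schur complement onto $V_1$ is therefore continuous at $\eta'=0$ in the normalized Hilbert–Schmidt norm. It follows that $\Phi(\eta,\eta')\to\varphi^\infty+\varepsilon\log r^2$ as $\eta'\to0$. This proves the second bound in (3.5) for $\ell=\infty$.

For finite $\ell$, the matrix $Y_0-Y$ has rank $O(\lambda^\ell N)$. By interlacing, $|\varphi^\ell-\varphi^\infty|\lesssim\ell\lambda^\ell$ at $\eta=\lambda^\ell$. Other values of $\eta$ are reached using $\partial_\eta\varphi^\ell\lesssim1$.

### A.4. Positivity of the density

Work on the pure tree with a small $\eta>0$. A dot denotes the derivative in $\log r^2$. Let $p_0=r^2/(r^2+\alpha\beta)$ be the value of $p_e$ on the diagonal edge of the root, and let $F=\mathbb Ep_0$. Then $2\dot U_\eta=F$, so $\Delta U_\eta=2\dot F/r^2$. By Section A.2,
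$$1-F\ge c,\qquad\mathbb E(1/p_0)=1+(\mathbb E\alpha)^2/r^2\le C .$$

Put $q_x=\eta g_x$. For a function $\xi$ on the edges, put $\xi_x=\sum_{e\ni x}\xi_e$ and
$$\mathcal Q(\xi,\xi)=\mathbb E\sum_x\Big[\frac12\sum_{e\ni x}\xi_e^2\Big(\frac1{p_e}-\frac1{1-p_e}\Big)+\frac{\xi_x^2}{q_x}\Big],$$
where $x$ runs over the two copies of the root.

This form is nonnegative (compare [26]). Indeed, let $(p_i)$ be a probability vector, let $\sum_i\xi_i=0$, and put $S=\sum_i\xi_i^2/p_i$. The Cauchy–Schwarz inequality gives $\xi_i^2\le(1-p_i)(S-\xi_i^2/p_i)$, that is, $\xi_i^2/(1-p_i)\le p_iS$. Sum over $i$, and apply the result to $(q_x,(p_e))$ and $(-\xi_x,(\xi_e))$.

All logarithmic derivatives of messages are $O(1/\eta)$. Differentiating (A.1) gives
$$\dot p_e\Big(\frac1{p_e}-\frac1{1-p_e}\Big)=\mathbf 1_{\{e\text{ diagonal}\}}+\frac{\dot q_x}{q_x}+\frac{\dot q_y}{q_y},\qquad\dot q_x=-\sum_{e\ni x}\dot p_e .$$
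By mass transport, $\mathcal Q(\xi,\dot p)=\mathbb E\xi_0$, where $\xi_0$ is the value of $\xi$ on the diagonal edge of the root. In particular $\mathcal Q(\dot p,\dot p)=\dot F$.

Take $\xi=\mathbf 1_{\rm diagonal}-p$, so that $\xi_x=q_x$. Then
$$\mathcal Q(\xi,\dot p)=1-F,\qquad\mathcal Q(\xi,\xi)\le3+\mathbb E(1/p_0).$$
The Cauchy–Schwarz inequality for $\mathcal Q$ gives $\dot F\ge c$, uniformly in $\eta$. Letting $\eta\to0$, we obtain $\Delta U\ge c$. ∎
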